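\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,cite,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}{Example}

\begin{document}

\begin{abstract}
Tran and Yu proved that a stable product-mix auction with two types of product has competitive equilibrium, and that this fails for three or more types. We prove that a stable auction with any number $n$ of product types has competitive equilibrium if the edges of its demand complexes have lattice length at least $n$. Length $n-2$ is not enough. More precisely, length $d$ suffices for an agent whose bundles span a space of dimension $d$, and this is optimal for $2\le d<n$. With a cubic bound in place of the linear one, only the first group of agents needs long edges. As a consequence, every $d$-dimensional lattice polytope whose edges have length at least $d$ has the integer decomposition property. The best earlier bound was $2d(d+1)$.
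\end{abstract}

\title[Stable Auctions and Polytopes with Long Edges]{Stable Product-Mix Auctions and Polytopes with Long Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

In a product-mix auction \cite{Klemperer}, several types of indivisible goods are sold at once. The agents report what each bundle is worth to them, and the auctioneer announces one price for each type. The hope is for a \emph{competitive equilibrium}: prices at which the supply can be shared out exactly, with every agent receiving a bundle that she likes best. Since the goods cannot be split, such prices need not exist. The obstruction is geometric. A lattice point in a Minkowski sum of lattice polytopes need not be a sum of lattice points of the summands.

The Unimodularity Theorem of Danilov, Koshevoy and Murota \cite{DKM} and of Baldwin and Klemperer \cite{BK} removes this obstruction by restricting the directions in which demand can change. Tran and Yu \cite{TY} proposed a condition that allows arbitrary directions. They call an auction \emph{stable} if some group of agents has competitive equilibrium on its own, and is indifferent between two bundles at every price at which another agent is. For two types of product, stability implies competitive equilibrium \cite[Theorem 6.4]{TY}. Their proof rests on a theorem about lattice polygons by Haase, Nill, Paffenholz and Santos \cite{HNPS}. For three or more types the implication is false, and Tran and Yu related the search for a substitute to the Oda Conjecture \cite{Oda} on smooth polytopes. Curtis and Liu \cite{CL} recently proved that smooth three-dimensional polytopes have the integer decomposition property (IDP). To our knowledge the general conjecture remains open; see \cite{CLL} for its various forms and for other known cases.

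A second line of work replaces smoothness by size. The dilate $cP$ of a $d$-dimensional lattice polytope has IDP for all integers $c\ge d-1$ \cite{BGT}. Edges that are long but whose lengths have no common factor are harder to exploit. In 2012, Gubeladze \cite{Gubeladze} proved that a polytope has IDP if all its edges have lattice length at least $4d(d+1)$. Haase and Hofmann \cite{HH} lowered this to $2d(d+1)$, which is the best bound we know of. They also considered pairs $P,Q$ in which the normal fan of $P$ refines that of $Q$, as happens in a stable auction. They showed that the lattice points of $P+Q$ decompose if each edge of $P$ is at least $d$ times as long as the corresponding edge of $Q$. Arzhantsev \cite{Arzhantsev} showed that the lattice points of $cP+cQ$ decompose for all multiples $c$ of some integer depending on $P$ and $Q$. Neither of these two results on pairs gives a threshold that depends on the dimension alone.

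We make three contributions. First, we obtain an equilibrium theorem for stable auctions with any number $n$ of product types: it suffices that the edges of the demand complexes have length at least $n$ (Theorem~\ref{thm:main}). An agent whose bundles span a space of dimension $d$ needs only length $d$, however many products and agents there are. This bound is optimal for $2\le d<n$, and within one of optimal for $d=n$. Second, if the edges of the distinguished group have length at least $n(n+1)^2/4$, then no length condition on the other agents is needed. Third, we deduce that edges of length $d$ imply IDP in dimension $d$ (Corollary~\ref{cor:idp}), while length $d-2$ does not. The linear bounds come from placing a Minkowski average of lattice parallelepipeds inside the set of fractional allocations. Such an average always contains a lattice point, as we show using H\"ormander's $L^2$ estimate.

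We review stable auctions in \S\ref{sec:stable}. In \S\ref{sec:main} we state the main theorem and reduce it to a statement about two polytopes, which we prove in \S\ref{sec:sums}. In \S\ref{sec:oda} we give applications to refinements, to IDP and to the Oda Conjecture, and say what is left open.

\vskip12pt
\noindent\textbf{Notations.} Polytopes are non-empty, and may have arbitrary real vertices unless they are called lattice polytopes. For a polytope $P\subset\R^n$ and $\xi\in\R^n$, let $h_P(\xi)=\max_{x\in P}\xi\cdot x$, and let $P^\xi$ be the face on which the maximum is attained. Thus $P^0=P$, $(P+Q)^\xi=P^\xi+Q^\xi$, and
\begin{equation}\label{eqn:faces}
(P^\xi)^\eta=P^{\xi+\eps\eta}\quad\text{for all sufficiently small }\eps>0.
\end{equation}
An edge of a lattice polytope has the form $[v,v+kg]$, where $g\in\Z^n$ is primitive and $k$ is a positive integer. We call $k$ its \emph{length} and $\pm g$ its \emph{primitive directions}. We write $S_d=\conv(0,e_1,\dots,e_d)$.

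\section{Stable Auctions.}\label{sec:stable}

We use the setting of \cite{TY}. There are $n$ types of goods and $J$ agents. Agent $j$ has a valuation $u^j:A^j\to\R$ on a finite non-empty set $A^j\subset\Z^n$ of bundles, and we put
$$d_j:=\dim\conv(A^j)\le n.$$
For any valuation $u:A\to\R$ and price $p\in\R^n$, the \emph{demand set} and its convex hull are
$$D_u(p):=\arg\max_{a\in A}\{u(a)-p\cdot a\},\qquad P_u(p):=\conv D_u(p).$$
The polytopes $P_u(p)$ are the faces of a subdivision $\Delta_u$ of $\conv(A)$, the \emph{demand complex}. A small change of price selects a face:
\begin{equation}\label{eqn:perturb}
P_u(p-\eps\xi)=P_u(p)^\xi\quad\text{for all sufficiently small }\eps>0.
\end{equation}
The complex $\Delta_u$ is dual to the tropical hypersurface $T(f_u)$ of the function $f_u(x)=\max_{a\in A}\{u(a)+a\cdot x\}$. Explicitly, $-p\in T(f_u)$ if and only if $|D_u(p)|\ge2$. Let $\widetilde u$ be the smallest concave function on $\conv(A)$ that dominates $u$. The valuation $u$ is \emph{concave} if $A=\conv(A)\cap\Z^n$ and $u=\widetilde u$ on $A$.

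The \emph{aggregate valuation} $U$ is defined on $A^1+\dots+A^J$ by
$$U(a):=\max\Big\{\sum_j u^j(a^j)\ \Big|\ a^j\in A^j,\ \sum_j a^j=a\Big\}.$$
The auction \emph{has competitive equilibrium} if every lattice point of $\conv(A^1+\dots+A^J)$ lies in $D_U(p)$ for some price $p$. We need the following standard facts.

\begin{lemma}[{\cite[Lemmas 3.1 and 3.2]{TY}}]\label{lem:basic}
For every price $p$ we have $D_U(p)=\sum_jD_{u^j}(p)$. A valuation $u$ is concave if and only if $D_u(p)=P_u(p)\cap\Z^n$ for all $p$. The auction has competitive equilibrium if and only if $U$ is concave.
\end{lemma}

\begin{definition}[{\cite[Definition 6.1]{TY}}]\label{defn:stable}
Suppose that all agents have concave valuations. Partition them into non-empty sets with aggregate valuations $U^1,\dots,U^K$. The partition is \emph{stable} if the auction among the agents of the first set has competitive equilibrium, and $T(f_{U^k})\subseteq T(f_{U^1})$ for all $k$. An auction is \emph{stable} if it has a stable partition.
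\end{definition}

By Lemma~\ref{lem:basic}, the two conditions say that $U^1$ is concave and that, for every agent $j$ and price $p$,
\begin{equation}\label{eqn:stable}
|D_{u^j}(p)|\ge2\quad\Longrightarrow\quad |D_{U^1}(p)|\ge2 .
\end{equation}
Only some edges of $\Delta_{U^1}$ will matter for a given agent.

\begin{definition}
An edge $E$ of $\Delta_{U^1}$ is \emph{shared with agent $j$} if there is a price $p$ such that $P_{U^1}(p)=E$ and $|D_{u^j}(p)|\ge2$.
\end{definition}

For $n\ge3$, a stable auction can fail to have competitive equilibrium even when all its edges are fairly long.

\begin{example}\label{ex:sharp}
Let $2\le d\le n-1$, let $N$ be a positive integer, and put
$$r=e_1+\dots+e_d+(d+1)e_{d+1},\qquad P=(d-1)S_d+[0,Nr],\qquad Q=NS_d.$$
Take two agents whose valuations are zero on $P\cap\Z^n$ and on $Q\cap\Z^n$ respectively. Both valuations are concave. Since $S_d$ is a Minkowski summand of $P$, the partition $\{1\},\{2\}$ is stable. We have $d_2=d$, the edges of $Q$ have length $N$, and the edges of $P$ shared with agent $2$ have length $d-1$.

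The bundle $a=e_1+\dots+e_{d+1}$ lies in $P+Q$, because
$$a-\tfrac1{d+1}r=\tfrac d{d+1}(e_1+\dots+e_d)\in dS_d\subseteq (d-1)S_d+NS_d.$$
In any allocation of $a$, agent $1$ receives a lattice point $b\in P$ with $b_{d+1}=1$. Then $b\in\frac1{d+1}r+(d-1)S_d$, so $b_1,\dots,b_d$ are positive integers with sum at most $\frac d{d+1}+d-1<d$. This is impossible, so competitive equilibrium fails at $a$.
\qed
\end{example}

\section{The Long Edge Theorem.}\label{sec:main}

We can now state the main result. The length of an edge of $\Delta_u$ is the weight of the dual facet of $T(f_u)$. It counts the primitive steps by which demand moves when the price crosses that facet.

\begin{theorem}[Long Edge Theorem]\label{thm:main}
Consider a product-mix auction with any number of product types and agents, together with a stable partition. Suppose that each agent $j$ outside the first set satisfies one of the following conditions.
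\begin{enumerate}
\item[(a)] The edges of $\Delta_{u^j}$, and the edges of $\Delta_{U^1}$ shared with $j$, have length at least $d_j$.
\item[(b)] The edges of $\Delta_{U^1}$ shared with $j$ have length at least $d_j(d_j+1)^2/4$.
\end{enumerate}
Then the auction has competitive equilibrium.
\end{theorem}

By Example~\ref{ex:sharp}, for $2\le d_j<n$ the bound on the shared edges in (a) cannot be lowered to $d_j-1$, no matter how long the edges of $\Delta_{u^j}$ are. Taking $d=n-1$ there shows that a bound depending only on $n$ must be at least $n-1$.

We will deduce Theorem~\ref{thm:main} from a statement about two polytopes. For the sake of an induction, the first polytope may have non-integral vertices.

\begin{definition}
Let $Q\subset\R^n$ be a lattice polytope and let $c\ge0$ be real. A polytope $P\subset\R^n$ is \emph{$c$-long over $Q$} if, for every $\xi\in\R^n$ such that $Q^\xi$ is an edge with primitive direction $g$, the face $P^\xi$ contains a translate of $[0,cg]$.
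\end{definition}

\begin{theorem}\label{thm:poly}
Let $Q\subset\R^n$ be a lattice polytope of dimension $d$, and let $P\subset\R^n$ be a polytope. Suppose that either
\begin{enumerate}
\item[(a)] $P$ is $d$-long over $Q$ and all edges of $Q$ have length at least $d$, or
\item[(b)] $P$ is $\frac14d(d+1)^2$-long over $Q$.
\end{enumerate}
Then
\begin{equation}\label{eqn:cover}
P+Q=P+(Q\cap\Z^n).
\end{equation}
\end{theorem}

Equation \eqref{eqn:cover} concerns all real points of $P+Q$. The idea of proving such a covering statement by induction over faces is due to Gubeladze \cite{Gubeladze}. Haase and Hofmann \cite{HH} extended it to pairs, which they call \emph{convex-normal}. The bound on $P$ in (a) is optimal for every $1\le d\le n$. Indeed, for $P=sS_d$ with $0\le s<d$ and $Q=dS_d$, the point $t(e_1+\dots+e_d)$ with $s/d<t<1$ violates \eqref{eqn:cover}.

\begin{lemma}\label{lem:long}
Let $P$ be $c$-long over $Q$.
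\begin{enumerate}
\item For every $s\ge0$ and every polytope $R$, the polytope $sP+R$ is $sc$-long over $Q$.
\item For every $\xi$, the face $P^\xi$ is $c$-long over $Q^\xi$. It contains a translate of $[0,cg]$ for every primitive edge direction $g$ of $Q^\xi$.
\item If $H$ is a translate of $\aff(Q)$ that meets $P$, then $P\cap H$ is $c$-long over $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $(sP+R)^\xi=sP^\xi+R^\xi$. Part (2) follows from \eqref{eqn:faces}, since every edge of $Q^\xi$ has the form $(Q^\xi)^\eta$.

For (3), let $Q^\xi$ be an edge with primitive direction $g$. By linear programming duality there is a $\xi'$ such that $\xi'-\xi$ is constant on $H$ and $(P\cap H)^\xi=P^{\xi'}\cap H$. Then $Q^{\xi'}=Q^\xi$. Put $F=P^{\xi'}$ and project $F$ along $g$. The fiber of $F$ over a vertex of the image has the form $F^\eta$ with $\eta\cdot g=0$. As $(Q^{\xi'})^\eta=Q^{\xi'}$, this fiber contains a translate of $[0,cg]$ by (2). By convexity, so does every non-empty fiber. The fiber through a point of $F\cap H$ lies in $H$, which proves (3).
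\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:poly}]
Let $1,\dots,m$ be the agents outside the first set. Let $a$ be a lattice point of $\conv(A^1+\dots+A^J)$, and choose $p$ with $a\in P_U(p)$. Put $P=P_{U^1}(p)$ and $Q_j=P_{u^j}(p)$, so that $a\in P+Q_1+\dots+Q_m$. We have $\dim Q_j\le d_j$, and the edges of $Q_j$ are edges of $\Delta_{u^j}$.

We claim that $P$ is $c$-long over $Q_j$ if all edges shared with $j$ have length at least $c$. Let $Q_j^\xi$ be an edge with primitive direction $g$. For generic $\eta\in g^\perp$, the face $(P^\xi)^\eta$ is a point or a segment parallel to $g$, and $(Q_j^\xi)^\eta=Q_j^\xi$. Applying \eqref{eqn:perturb} twice gives a price $p'$ with $P_{U^1}(p')=(P^\xi)^\eta$ and $P_{u^j}(p')=Q_j^\xi$. By \eqref{eqn:stable}, $(P^\xi)^\eta$ is not a point. It is therefore an edge shared with $j$, and the claim follows.

By Lemma~\ref{lem:long}(1), Theorem~\ref{thm:poly} applies to the pair $P+Q_1+\dots+Q_{j-1}$ and $Q_j$. Using it for $j=m,\dots,1$ in turn, we get
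$$a=b+a^1+\dots+a^m,\qquad b\in P,\quad a^j\in Q_j\cap\Z^n.$$
Then $b$ is a lattice point too. Since $U^1$ and the $u^j$ are concave, Lemma~\ref{lem:basic} gives $b\in D_{U^1}(p)$ and $a^j\in D_{u^j}(p)$. Hence $a\in D_U(p)$.
\end{proof}

\section{Lattice Points in Minkowski Sums.}\label{sec:sums}

In this section we prove Theorem~\ref{thm:poly}. Given $x\in P+Q$, we must find a lattice point in $Q\cap(x-P)$, which is the set of fractional bundles that can be given to the owner of $Q$.

Here is the plan for part (a). We would be done if $Q\cap(x-P)$ contained a translate of a $d$-dimensional lattice parallelepiped. We show that every $x$ not handled by induction is a convex combination of points with this property. Then $Q\cap(x-P)$ contains a Minkowski average of such parallelepipeds. So we begin by showing that an average is enough.

\subsection{Averages of lattice parallelepipeds.}

\begin{proposition}\label{prop:average}
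For $j=1,\dots,m$, let $g_{j1},\dots,g_{jd}\in\Z^d$ be linearly independent, and let $\Pi_j=\sum_{k=1}^d[0,g_{jk}]$. Let $\mu_1,\dots,\mu_m$ be positive numbers with sum $1$. Then for every $\theta\in\R^d$, the polytope $K=\theta+\sum_j\mu_j\Pi_j$ contains a point of $\Z^d$.
\end{proposition}

It matters that the generators are integral: Codenotti, Freyer and Krivoku\'ca \cite[\S3]{CFK} give two parallelograms that tile the plane by $\Z^2$ and whose average does not cover it. If the $\Pi_j$ come with equal weights from all $d$-subsets of $N$ lattice vectors in general position, the proposition says that the zonotope of these vectors has covering radius at most $d/N$. The covering radius of these zonotopes was studied by Henze and Malikiosis \cite{HM} and recently by Alon, Buci\'c and Davies \cite[Theorem 4]{ABD}, and we claim no novelty for that case.

We use the following form of H\"ormander's theorem \cite{Hormander}. It is \cite[Corollary 5.3]{Demailly}, applied to $(d,1)$-forms with the K\"ahler form $i\partial\bar\partial\psi$. Lebesgue measure is denoted by $dV$.

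\begin{theorem}[H\"ormander, Demailly]\label{thm:hormander}
Let $\Omega\subseteq\CC^d$ be a pseudoconvex domain. Let $\varphi\not\equiv-\infty$ be plurisubharmonic on $\Omega$, and let $\psi$ be smooth and strictly plurisubharmonic on $\Omega$. Let $\alpha$ be a smooth, compactly supported, $\bar\partial$-closed $(0,1)$-form with $\int_\Omega|\alpha|^2e^{-\varphi}\,dV<\infty$. Then there is a locally square integrable function $\sigma$ with
$$\bar\partial\sigma=\alpha\qquad\text{and}\qquad\int_\Omega|\sigma|^2e^{-\varphi-\psi}\,dV<\infty .$$
\end{theorem}

Producing a holomorphic function from a weight with an isolated non-integrable singularity is a standard technique; see \cite{Bombieri,Demailly}, and \cite{Nazarov} for a use in convex geometry. Here the function will be a Laurent series whose exponents lie close to $K$.

\begin{proof}[Proof of Proposition~\ref{prop:average}]
Let $\Omega=(\CC\setminus\{0\})^d$, which is pseudoconvex, and let $\one=(1,\dots,1)\in\Omega$. Fix $0<\eps<1$ and define
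\begin{align*}
\varphi_j(z)&=\sum_{k=1}^d\log|z^{g_{jk}}-1|^2,\qquad\qquad \psi(z)=\eps\log(1+|z|^2),\\
\varphi(z)&=(1-\eps)\sum_{j=1}^m\mu_j\varphi_j(z)+\eps d\log|z-\one|^2+\sum_{i=1}^d(\theta_i+1)\log|z_i|^2 .
\end{align*}
The last sum is pluriharmonic on $\Omega$, so $\varphi$ is plurisubharmonic. The function $\psi$ is smooth and strictly plurisubharmonic. We record three properties of these weights.

First, $e^{-\varphi}$ is not integrable near $\one$. Indeed, $|z^g-1|=O(|z-\one|)$ there for every $g\in\Z^d$, so $e^{-\varphi}$ is at least a positive constant times $|z-\one|^{-2d}$.

Second, $e^{-\varphi}$ is locally integrable on $\Omega\setminus\{\one\}$. By convexity of the exponential,
$$e^{-(1-\eps)\sum_j\mu_j\varphi_j}\le\sum_j\mu_je^{-(1-\eps)\varphi_j}.$$
For fixed $j$, linear independence of the $g_{jk}$ implies that the monomials $w_k=z^{g_{jk}}$ are local coordinates at every point of $\Omega$. In these coordinates $e^{-(1-\eps)\varphi_j}=\prod_k|w_k-1|^{-2(1-\eps)}$, which is locally integrable. The other terms of $\varphi$ are continuous away from $\one$.

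Third, write $z_k=e^{t_k+i\vartheta_k}$. Then $|z^g-1|\le2\exp h_{[0,g]}(t)$, and both $|z-\one|^2$ and $1+|z|^2$ are at most a constant times $\exp(2h_{S_d}(t))$. Therefore, for some constant $C$,
\begin{equation}\label{eqn:growth}
\varphi+\psi\le2h_{K_\eps}(t)+2\sum_kt_k+C,
\end{equation}
where
$$K_\eps:=\theta+(1-\eps)\sum_j\mu_j\Pi_j+\eps(d+1)S_d.$$

Now let $\chi$ be a smooth function with compact support in $\Omega$ that equals $1$ near $\one$. By the second property, Theorem~\ref{thm:hormander} applies to $\alpha=\bar\partial\chi$. Let $\sigma$ be the solution. Then $F=\chi-\sigma$ is holomorphic on $\Omega$. It is not identically zero, for otherwise $\sigma=1$ near $\one$, contradicting the first property.

Outside a compact set we have $F=-\sigma$. Since $dV=e^{2\sum_kt_k}\,dt\,d\vartheta$, the bound \eqref{eqn:growth} gives
$$\int_{\R^d}\int_{[0,2\pi]^d}|F|^2e^{-2h_{K_\eps}(t)}\,d\vartheta\,dt<\infty .$$
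Expand $F=\sum_{y\in\Z^d}c_yz^y$ in a Laurent series, and pick $y$ with $c_y\ne0$. By Parseval's identity in $\vartheta$,
$$\int_{\R^d}e^{2(y\cdot t-h_{K_\eps}(t))}\,dt<\infty .$$
If $y$ were not in $K_\eps$, the exponent would be positive on a non-empty open cone, and the integral would diverge. So $K_\eps$ contains a lattice point.

The sets $K_\eps$ are uniformly bounded, so a single lattice point lies in $K_\eps$ for a sequence of values $\eps\to0$. Since $K_\eps\to K$ in the Hausdorff metric, this point lies in $K$.
\end{proof}

\subsection{The linear bound.}

The next lemma writes a point of a Minkowski sum in terms of a chain of faces. It iterates the subdivision obtained by pulling a vertex of one summand, which is used in \cite{HH}. We choose all the vertices by means of one linear function.

\begin{lemma}\label{lem:pull}
Let $R,Q\subset\R^n$ be polytopes, let $s_0>0$ and $x\in s_0R+Q$, and let $\ell$ be a linear function on $\R^n$. Then for some $m\ge0$ there are
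\begin{itemize}
\item chains of faces $R=R_0\supseteq\dots\supseteq R_m$ and $Q=Q_0\supseteq\dots\supseteq Q_m$, where $R_i=R^{\xi_i}$ and $Q_i=Q^{\xi_i}$ for a common vector $\xi_i$,
\item numbers $s_0\ge s_1\ge\dots\ge s_m>s_{m+1}=0$, and
\item points $w_i\in R_i$ maximizing $\ell$ on $R_i$, and a point $q\in Q_m$,
\end{itemize}
such that
\begin{equation}\label{eqn:pull}
x=q+\sum_{i=0}^m(s_i-s_{i+1})w_i .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $\dim(R+Q)$. Let $w_0$ maximize $\ell$ on $R$. Replacing $R$ by $R-w_0$ and $x$ by $x-s_0w_0$, we may assume that $w_0=0$. Let $s_1$ be the least $s\in[0,s_0]$ with $x\in sR+Q$. If $s_1=0$, take $m=0$ and $q=x$. This includes the case where $R+Q$ is a point.

Let $s_1>0$. Suppose that $x$ is in the relative interior of $s_1R+Q$, and pick $q_0\in Q\subseteq s_1R+Q$. Then $x=(1-\delta)x'+\delta q_0$ for some $x'\in s_1R+Q$ and $0<\delta<1$. This gives $x\in(1-\delta)s_1R+Q$, contradicting the choice of $s_1$. So $x$ lies in a proper face $s_1R^\xi+Q^\xi$. Apply the induction hypothesis to $R^\xi$, $Q^\xi$ and $s_1$. By \eqref{eqn:faces}, the resulting pairs of faces have the required form.
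\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
We use induction on $d$, the case $d=0$ being trivial. Let $d\ge1$ and put $R=\frac1dP$, which is $1$-long over $Q$. Suppose for contradiction that some $x\in P+Q$ is not in $P+(Q\cap\Z^n)$.

We first note that for $0\le s\le d$ and $\xi\in\R^n$,
\begin{equation}\label{eqn:deep}
x\in(d-s)R+sR^\xi+Q^\xi\quad\Longrightarrow\quad s\le\dim Q^\xi .
\end{equation}
Indeed, suppose that $k:=\dim Q^\xi<s$. Then $k<d$, the edges of $Q^\xi$ have length at least $k$, and $sR^\xi$ is $k$-long over $Q^\xi$ by Lemma~\ref{lem:long}. By induction,
$$(d-s)R+sR^\xi+Q^\xi=(d-s)R+sR^\xi+(Q^\xi\cap\Z^n)\subseteq P+(Q\cap\Z^n),$$
so this set does not contain $x$.

A \emph{corner} of $Q$ is a parallelepiped $C=v+\sum_{k=1}^d[0,g_k]$, where $v$ is a vertex of $Q$ and $g_1,\dots,g_d$ are linearly independent primitive vectors pointing from $v$ along edges of $Q$. Since these edges have length at least $d$,
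$$C\subseteq\conv(v,v+dg_1,\dots,v+dg_d)\subseteq Q .$$
There are finitely many corners, so the set
$$G:=\{x'\in\R^n\mid x'-C\subseteq P\text{ for some corner }C\}$$
is compact. We claim that $x\in\conv(G)$. By the separation theorem, it suffices to find, for each linear function $\ell$, a point $x'\in G$ with $\ell(x')\le\ell(x)$.

Apply Lemma~\ref{lem:pull} with $s_0=d$. Put $k_i=\dim Q_i$ for $0\le i\le m$, and $k_{m+1}=0$. By \eqref{eqn:pull} we have $x\in(d-s_i)R+s_iR_i+Q_i$ for $0\le i\le m$. So \eqref{eqn:deep} gives
\begin{equation}\label{eqn:sk}
s_i\le k_i\ \text{ for }1\le i\le m,\qquad s_0=k_0=d,\qquad s_{m+1}=k_{m+1}=0 .
\end{equation}
Let $v$ be a vertex of $Q_m$ that minimizes $\ell$ on $Q_m$. The edges of $Q_i$ at $v$ span $\aff(Q_i)$. Extending a basis successively for $i=m,\dots,0$, we find a corner $C=v+\sum_k[0,g_k]$ such that $g_1,\dots,g_{k_i}$ are edge directions of $Q_i$ for every $i$. For $k_{i+1}<k\le k_i$, Lemma~\ref{lem:long}(2) provides a point $b_k$ with $[b_k-g_k,b_k]\subseteq R_i$. Put $x'=v+b_1+\dots+b_d$. Then
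$$x'-C=\sum_{k=1}^d[b_k-g_k,b_k]\subseteq dR=P,$$
so $x'\in G$. Moreover $\ell(v)\le\ell(q)$, and $\ell(b_k)\le\ell(w_i)$ for $k_{i+1}<k\le k_i$. Using \eqref{eqn:pull} and summing by parts,
\begin{align*}
\ell(x)-\ell(x')&\ge\sum_{i=0}^m\big((s_i-s_{i+1})-(k_i-k_{i+1})\big)\ell(w_i)\\
&=\sum_{i=1}^m(k_i-s_i)\big(\ell(w_{i-1})-\ell(w_i)\big).
\end{align*}
Every term of the last sum is non-negative, by \eqref{eqn:sk} and because $R_{i-1}\supseteq R_i$. This proves the claim.

Write $x=\sum_j\mu_jx_j$ as a convex combination, with positive weights, of points $x_j\in G$. Choose corners $C_j$ with $x_j-C_j\subseteq P$, and put $K=\sum_j\mu_jC_j$. By convexity, $K\subseteq Q$ and $x-K\subseteq P$. Identify $\aff(Q)$ with $\R^d$ so that $\aff(Q)\cap\Z^n$ becomes $\Z^d$. By Proposition~\ref{prop:average}, $K$ contains a lattice point $y$. Then $x=(x-y)+y$ lies in $P+(Q\cap\Z^n)$, a contradiction.
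\end{proof}

\subsection{The cubic bound.}

When $Q$ has short edges, it need not contain its corners. In that case we round a point of $Q$ to a nearby lattice point of $Q$, and use a fixed point argument to make room in $P$ for the error.

\begin{lemma}\label{lem:round}
Let $F$ be a lattice polytope of dimension $k$ and let $q\in F$. There is a lattice point $y\in F$ such that $q-y=\sum_it_ig_i$, where the $g_i$ are primitive edge directions of $F$, $t_i\ge0$, and $\sum_it_i\le k(k+1)/4$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Choose a vertex $v$ and $k$ linearly independent primitive edge directions of $F$. Round the coordinates of $q-v$ in this basis to the nearest integers. This gives a lattice point $y'\in\aff(F)$ such that $q-y'$ is a non-negative combination of primitive edge directions with total weight at most $k/2$. If $y'\in F$, we are done. Otherwise the segment $[q,y']$ contains a point $q'$ of a facet of $F$, and $q-q'$ also has weight at most $k/2$. Apply the induction hypothesis to $q'$ and this facet. The total weight is at most $k/2+k(k-1)/4=k(k+1)/4$.
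\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(b)]
We may assume that $d\ge1$. Let $c=d(d+1)^2/4$ and $x\in P+Q$. By Lemma~\ref{lem:long}(3) we may replace $P$ by $P\cap(x-\aff(Q))$. Then $x$ still lies in $P+Q$, and $\dim P\le d$.

For $w\in\R^n$, let $\pi(w)$ be the point of $Q$ nearest to $w$, and put $\xi(w)=w-\pi(w)$. Both maps are continuous, and $\pi(w)\in Q^{\xi(w)}$. Define
$$\Gamma(w):=\{b\in P^{\xi(w)}\mid b+(d+1)(\pi(w)-y)\in P\text{ for some }y\in Q\cap\Z^n\}.$$
This set is non-empty. To see this, apply Lemma~\ref{lem:round} to $\pi(w)\in Q^{\xi(w)}$ to get $\pi(w)-y=\sum_{i\ge1}t_ig_i$. The numbers $\lambda_i=(d+1)t_i/c$ have sum at most $1$. By Lemma~\ref{lem:long}(2), $P^{\xi(w)}$ contains segments $[b_i,b_i+cg_i]$. For any $b_0\in P^{\xi(w)}$, the point $(1-\sum_i\lambda_i)b_0+\sum_i\lambda_ib_i$ then lies in $\Gamma(w)$.

Since $Q\cap\Z^n$ is finite, $\Gamma$ has a closed graph. By Carath\'eodory's theorem and the compactness of $P$, so does $w\mapsto\conv\Gamma(w)$. Thus $b\mapsto\conv\Gamma(x-b)$ is a correspondence from the compact convex set $P$ to itself, with closed graph and non-empty convex values. By Kakutani's theorem \cite{Kakutani} there is a point $b\in\conv\Gamma(x-b)$.

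Put $w=x-b$, $q=\pi(w)$ and $\xi=\xi(w)$. Then $x=b+q+\xi$ and $b+q\in(P+Q)^\xi$. As $x\in P+Q$, we get $|\xi|^2=\xi\cdot(x-b-q)\le0$. Hence $x=b+q$.

Since $\dim P\le d$, we can write $b=\sum_{i=0}^d\mu_ib'_i$ as a convex combination of points $b'_i\in\Gamma(w)$, with $\mu_0\ge1/(d+1)$. Let $y\in Q\cap\Z^n$ satisfy $b'_0+(d+1)(q-y)\in P$. Then $b'_0+\mu_0^{-1}(q-y)\in P$ by convexity, and so
$$x-y=\mu_0\big(b'_0+\mu_0^{-1}(q-y)\big)+\sum_{i=1}^d\mu_ib'_i\in P.$$
Therefore $x\in P+(Q\cap\Z^n)$.
\end{proof}

\section{Refinements and the Oda Conjecture.}\label{sec:oda}

\subsection{Refinements of stable auctions.}

Long edges arise when goods are sold in smaller units. For a positive integer $c$, the \emph{$c$-refinement} \cite[Definition 6.7]{TY} of a concave valuation $u:A\to\R$ is
$$\bar u(a)=c\,\widetilde u(a/c),\qquad a\in(c\conv(A))\cap\Z^n .$$
Its demand sets are $D_{\bar u}(p)=cP_u(p)\cap\Z^n$. So $\bar u$ is concave, it has the same tropical hypersurface as $u$, and its edges are $c$ times as long.

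Tran and Yu deduced from \cite{BGT} that if all agents have the same concave valuation, then the $c$-refinement of the auction has competitive equilibrium for $c\ge n-1$ \cite[Theorem 6.8]{TY}. Raising the threshold by one, we can allow the valuations to differ. In a stable partition, the first set can be merged into a single agent with the concave valuation $U^1$, and this does not change $U$. We do so before refining.

\begin{corollary}\label{cor:refine}
Consider an auction with $n$ product types and a stable partition whose first set is a single agent.
\begin{enumerate}
\item If $c\ge n$ and every valuation is replaced by its $c$-refinement, then the auction has competitive equilibrium.
\item If $c\ge n(n+1)^2/4$ and only the first valuation is replaced by its $c$-refinement, then the auction has competitive equilibrium.
\end{enumerate}
The conclusion of \textup{(1)} can fail for every $c$ with $1\le c\le n-2$.
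\end{corollary}

\begin{proof}
Refinement preserves concavity and tropical hypersurfaces, so the partition remains stable. Parts (1) and (2) now follow from conditions (a) and (b) of Theorem~\ref{thm:main}. For the last statement, take $d=c+1$ and $N=c$ in Example~\ref{ex:sharp}. That auction is the $c$-refinement of the stable auction with zero valuations on the lattice points of $S_d+[0,r]$ and of $S_d$.
\end{proof}

Exact dilates, as in (1), can also be approached through a theorem of Dobbins \cite{Dobbins}, by which every point of an $n$-dimensional polytope is the barycenter of $n$ points on its edges. Theorem~\ref{thm:main} does not need the edge lengths to have a common factor.

\subsection{The integer decomposition property.}

A lattice polytope $P$ has \emph{IDP} if, for all $k\ge1$, every lattice point of $kP$ is a sum of $k$ lattice points of $P$. Equivalently, any number of agents with the zero valuation on $P\cap\Z^n$ have competitive equilibrium.

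\begin{corollary}\label{cor:idp}
A lattice polytope of dimension $d$ whose edges all have length at least $d$ has IDP. More generally, if all agents have the same concave valuation $u:A\to\R$, and the edges of $\Delta_u$ have length at least $\dim\conv(A)$, then the auction has competitive equilibrium.
\end{corollary}

\begin{proof}
The partition into single agents is stable and satisfies condition (a) of Theorem~\ref{thm:main}.
\end{proof}

For each $n\ge3$, take $d=n-1$ and $N=n-2$ in Example~\ref{ex:sharp}. The prism $P$ has dimension $n$, and all its edges have length $n-2$. The last coordinate is non-negative on $P$, and no lattice point of $P$ has last coordinate $1$. On the other hand $a\in P+Q\subseteq2P$ has last coordinate $1$. So $P$ does not have IDP, and the least edge length that forces IDP in dimension $n$ is either $n-1$ or $n$.

\subsection{The Oda Conjecture for long edges.}

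Let $P,Q\subset\R^n$ be lattice polytopes such that the normal fan of $P$ refines that of $Q$. The Oda Conjecture predicts that if $P$ is smooth, then
\begin{equation}\label{eqn:oda}
(P+Q)\cap\Z^n=(P\cap\Z^n)+(Q\cap\Z^n).
\end{equation}
For long edges this holds without smoothness.

\begin{corollary}\label{cor:oda}
Let $P$ and $Q$ be lattice polytopes such that the normal fan of $P$ refines that of $Q$, and let $d=\dim Q$. Then \eqref{eqn:oda} holds if all edges of $P$ and of $Q$ have length at least $d$, or if all edges of $P$ have length at least $d(d+1)^2/4$.
\end{corollary}

\begin{proof}
Take the zero valuations on $P\cap\Z^n$ and on $Q\cap\Z^n$. If $P^\xi$ is a vertex, then so is $Q^\xi$. Hence \eqref{eqn:stable} holds, and Theorem~\ref{thm:main} applies.
\end{proof}

In particular, for polytopes in $\R^n$ every dilation factor $c\ge n$ works in Arzhantsev's theorem. In toric terms, let $L$ be an ample line bundle on a projective toric variety $X$ of dimension $n$, possibly singular. If $L$ has degree at least $n$ on every torus-invariant curve, then it gives a projectively normal embedding. If these degrees are at least $n(n+1)^2/4$, then $H^0(X,L)\otimes H^0(X,M)\to H^0(X,L\otimes M)$ is surjective for every nef line bundle $M$.

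These results do not settle the Oda Conjecture for smooth polytopes with short edges. They also leave two gaps for long edges. We do not know whether $n$ can be lowered to $n-1$ when $n\ge3$, and we do not know whether the cubic bound can be made linear. For $n=2$, the theorem of Tran and Yu shows that no length condition is needed at all. A positive answer to the following question would close both gaps, and would be best possible by Example~\ref{ex:sharp}.

\begin{question}
Suppose that an auction with $n\ge3$ product types has a stable partition in which all edges of $\Delta_{U^1}$ have length at least $n-1$. Must it have competitive equilibrium?
\end{question}

\end{document}
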